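\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dW}{\dot{W}}
\newcommand{\dk}{\dot{\kappa}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[Relativistic MHD with finite conductivity]{Ill-Posedness Beyond Gevrey Class 2 for Relativistic Magnetohydrodynamics with Finite Conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

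\begin{abstract}
We study a relativistic perfect fluid coupled to Maxwell's equations through Ohm's law with a finite, positive conductivity, either in flat spacetime or together with Einstein's equations. This is the standard model of resistive relativistic magnetohydrodynamics. It has been known since the 1960s to be solvable in a Gevrey class. We show that there is no corresponding theorem for smooth data, and we find the exact threshold. The Cauchy problem is well-posed in the Gevrey class $G^s$ for $1\le s\le 2$. On the other hand, arbitrarily close to a quiet fluid there are data that belong to $G^s$ for every $s>2$, satisfy all the constraints, and launch no $C^2$ solution, even locally. Both proofs use energy currents. In the second, the currents are combined with a sideways heat equation for the electric charge to produce a Carleman estimate.
\end{abstract}
\maketitle

\section{Introduction}

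Local existence theorems for relativistic matter are of two kinds. When the equations admit an energy estimate without loss of derivatives, they can be solved in Sobolev spaces, and hence for all smooth data. When they are only weakly hyperbolic, one can often still solve them in a Gevrey class $G^s$, in which the $n^{th}$ derivatives are bounded by $C^{n+1}n!^s$. Theorems of the second kind have repeatedly been upgraded to the first. This happened for ideal magnetohydrodynamics (compare \cite{Li} with \cite{An}), and recently for viscous fluids of Israel--Stewart type (compare \cite{BDHNR} with \cite{CSBDN}).

Our subject is a relativistic fluid that obeys Ohm's law with conductivity $0<\sigma<\infty$. We call its equations the RMHD$_\sigma$ system. It is the model on which simulations of resistive relativistic plasmas are commonly based \cite{Ko,PLRR,Ri}. Choquet-Bruhat \cite{CB66} solved its Cauchy problem in a Gevrey class in 1966. Schoepe, Hilditch and Bugner \cite{SHB} later found that the formulations used in simulations are only weakly hyperbolic. As we explain in Section \ref{SS:finite}, this does not decide whether smooth data launch solutions, and to our knowledge that question has remained open.

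We answer it with the method that Speck \cite{Sp} applied to the Euler--Nordstr\"om system. There one adds Christodoulou's energy current for the fluid \cite{Ch00,Ch07} to a current for the field, and uses the positivity of the sum on timelike covectors. Here is an informal version of our result. The precise statements are Theorems \ref{T:exist} and \ref{T:nonexist} in Section \ref{S:theorems}.

\begin{quote}
\textbf{Main Theorem.} Consider the RMHD$_\sigma$ system, with or without self-gravitation, for any analytic equation of state with subluminal sound speed and any positive analytic conductivity. If $1\le s\le2$, the Cauchy problem is locally well-posed in $G^s$. If $s>2$, there are data arbitrarily close in $G^s$ to those of a quiet fluid that satisfy the constraints and launch no $C^2$ solution in any future neighborhood of a certain point.
\end{quote}

The mechanism is visible in a formal calculation in the rest frame of the fluid. Let $q$ be the charge density, $v$ the velocity and $\rho+p$ the enthalpy density. The Ohmic current $\sigma v\times B$ turns vorticity into charge, and the force $qE$ turns charge into vorticity:
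\[
\pa_tq\approx-\sigma B\cdot\operatorname{curl}v,\qquad (\rho+p)\,\pa_t\operatorname{curl}v\approx\operatorname{grad}q\times E .
\]
Hence
\begin{equation}\label{E:formal}
\pa_t^2q+\frac{\sigma}{\rho+p}\,(E\times B)\cdot\operatorname{grad}q\approx0 .
\end{equation}
This is a heat equation in which time and one space variable have exchanged roles. Its modes of frequency $\lambda$ grow like $e^{c\sqrt\lambda\,t}$.

Growing modes do not by themselves exclude solutions of a nonlinear system. A hypothetical solution has only finite regularity, and one cannot assume that it is unique, since Holmgren's theorem fails for nonlinear systems \cite{Me93}. It might therefore contain a part, unrelated to the data, whose self-interaction cancels the growing mode. Our main estimate, Proposition \ref{P:carleman}, rules this out. It is a Carleman estimate for the equations of variation around a homogeneous solution with crossed electric and magnetic fields. It loses one derivative, which is harmless because the errors are quadratic.

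Several of our tools are classical. Convex exponential weights go back to Carleman and Calder\'on \cite{Ca}, and Lemma \ref{L:heat} is a variant of the estimates used for unique continuation for parabolic equations \cite{Mi}. Gevrey norms with a shrinking radius are standard. The superposition of infinitely many unstable packets is used for other fluid equations in \cite{BL,JO}. For nonlinear ill-posedness caused by non-real characteristics, see \cite{Me05,LNT}; the characteristics of our system are real at every state. Growth at the rate $\sqrt\lambda$ also occurs for the linearized Prandtl equation \cite{GD}.

\section{Remarks on Notation}

Greek indices run from $0$ to $3$, Latin indices run from $1$ to $3$, and repeated indices are summed. The metric $g$ has signature $(-,+,+,+)$. We write $t=x^0$, $x=(x^1,x^2,x^3)$ and $\T^3=(\R/2\pi\mathbb Z)^3$. The symbol $\nabla$ is the covariant derivative, while $\pa_x$ is the array of spatial coordinate derivatives. The variable dual to $x$ is $k$, so that $\pa_j$ has symbol $ik_j$. In Section \ref{S:theorems} a prime denotes $\pa_t$.

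We write $a\lesssim b$ if $a\le Cb$. Constants never depend on the large parameters $\beta,\tau,\lambda,j$ introduced below.

\section{The RMHD$_\sigma$ Model in Context}

\subsection{The equations}

The fluid is described by its pressure $p$, its entropy per particle $\eta$, its future-directed unit velocity $u$ and its proper charge density $q$. We assume that the number density $n$, the energy density $\rho$, the temperature $\Theta$ and the conductivity $\sigma$ are positive real-analytic functions of $(p,\eta)$ on an open set, and that
\begin{equation}\label{E:eos}
d\rho=\frac{\rho+p}{n}\,dn+n\Theta\,d\eta,\qquad \rho+p>0,\qquad c_s^{-2}:=\pa_p\rho>1 .
\end{equation}
Let $F$ be the electromagnetic field, and let $e^\mu=F^{\mu\nu}u_\nu$ be the electric field seen by the fluid. The RMHD$_\sigma$ system is
\begin{gather}
\nabla_\mu(nu^\mu)=0,\qquad \nabla_\mu\big[(\rho+p)u^\mu u^\nu+pg^{\mu\nu}\big]=F^{\nu\lambda}\mathcal J_\lambda,\label{E:fluid}\\
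dF=0,\qquad \nabla_\nu F^{\mu\nu}=\mathcal J^\mu,\qquad \mathcal J^\mu=qu^\mu+\sigma e^\mu .\label{E:maxwell}
\end{gather}
We treat two cases at once. In the \emph{flat case}, $g=\operatorname{diag}(-1,1,1,1)$. In the \emph{self-gravitating case}, the Einstein tensor of $g$ is required to equal
\begin{equation}\label{E:T}
\begin{gathered}
T^{\mu\nu}=(\rho+p)u^\mu u^\nu+pg^{\mu\nu}+T_{\rm em}^{\mu\nu}[F],\\
T_{\rm em}^{\mu\nu}[F]=F^{\mu\lambda}F^\nu{}_\lambda-\tfrac14g^{\mu\nu}F^{\alpha\lambda}F_{\alpha\lambda}.
\end{gathered}
\end{equation}

\subsection{Zero and infinite conductivity}

If $\sigma=0$, the ratio $q/n$ is constant along the flow. With this ratio as an unknown the equations are symmetric hyperbolic, as one sees from \eqref{E:sysW}--\eqref{E:sysk} below. The formal limit $\sigma=\infty$, in which $e=0$, is ideal magnetohydrodynamics. It too has a symmetric hyperbolic form \cite{An}. At both extremes, then, smooth data launch smooth solutions.

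\subsection{Finite conductivity}\label{SS:finite}

For $0<\sigma<\infty$, the existence theorem of \cite{CB66} rests on the Leray--Ohya theory of weakly hyperbolic systems; see also \cite{CB09}. Solvability in some Gevrey class is therefore not new. We give a direct proof that reaches $s=2$, in order to show that our non-existence theorem is sharp. For the non-relativistic analogue, Kawashima \cite{Ka} obtained Sobolev well-posedness for a special class of two-dimensional flows.

The closest earlier negative result is \cite{SHB}, which shows that the principal symbol is not diagonalizable. This excludes $L^2$ estimates without loss for the frozen-coefficient equations in the chosen variables. It cannot exclude existence. Indeed, once $q$ is eliminated by Gauss' law, $\sigma$ multiplies only undifferentiated terms. The principal symbol is thus the same as for $\sigma=0$, where smooth solutions exist. The obstruction \eqref{E:formal} comes from terms that this symbol does not see.

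\section{Reformulation of the RMHD$_\sigma$ System}

Put $\kappa=q/n$, $v^j=u^j/u^0$ and $\Pi^{\mu\nu}=g^{\mu\nu}+u^\mu u^\nu$. Our unknown is $U=(W,\kappa)$, where
\[
W=(\eta,p,u_1,u_2,u_3,F_{\mu\nu})\qquad\text{or}\qquad W=(\eta,p,u_1,u_2,u_3,F_{\mu\nu},g_{\mu\nu},\Phi_{\alpha\mu\nu})
\]
in the flat and the self-gravitating case respectively. Here $\Phi_\alpha$ stands for $\pa_\alpha g$, and we suppress the last two indices. The \emph{admissible set} $\mathcal O$ consists of the $W$ for which $(p,\eta)$ lies in the domain of the equation of state and $g$ is Lorentzian with $g^{00}<0$. The components $u^\mu$, with $u^0>0$, are analytic functions on $\mathcal O$.

In the self-gravitating case we use wave coordinates, $\square_gx^\mu=0$, with $g_{00}=-1$ and $g_{0j}=0$ at $t=0$. We need the following standard facts \cite{CB09}. Every smooth development has such coordinates near any point of the initial slice, extending given coordinates on the slice. The initial values of $g$ and $\Phi$ are then determined by the first and second fundamental forms. Einstein's equations take the form $g^{\alpha\beta}\pa_\alpha\pa_\beta g=\mathcal R(W)$ with $\mathcal R$ analytic. Conversely, a smooth solution of this equation with $\nabla_\mu T^{\mu\nu}=0$ solves Einstein's equations in wave coordinates, provided that the Einstein constraints and the wave coordinate condition hold at $t=0$.

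We split \eqref{E:fluid}--\eqref{E:maxwell} along $u$ and $u^\perp$ and use \eqref{E:eos}. This gives the \emph{reduced system}
\begin{gather}
u^\mu\pa_\mu\eta=\frac{\sigma|e|^2}{n\Theta},\qquad
\frac{u^\mu\pa_\mu p}{(\rho+p)c_s^2}+\nabla_\mu u^\mu=-\frac{\sigma|e|^2\pa_\eta n}{n^2\Theta},\label{E:r1}\\
(\rho+p)u^\mu\nabla_\mu u^\nu+\Pi^{\mu\nu}\pa_\mu p=n\kappa e^\nu+\sigma\Pi^\nu_\lambda F^{\lambda\mu}e_\mu,\label{E:r2}\\
\Pi^\lambda_\mu\nabla_\nu F^{\mu\nu}=\sigma e^\lambda,\qquad \Pi^\lambda_\mu\nabla_\nu{*F}^{\mu\nu}=0,\label{E:r3}\\
g^{\alpha\beta}\pa_\alpha\Phi_\beta=\mathcal R(W),\qquad u^\alpha(\pa_\alpha\Phi_\beta-\pa_\beta\Phi_\alpha)=0,\qquad u^\alpha\pa_\alpha g=u^\alpha\Phi_\alpha,\label{E:r4}\\
nu^\mu\pa_\mu\kappa+\nabla_\mu(\sigma e^\mu)=0.\label{E:r5}
\end{gather}
In the flat case \eqref{E:r4} is omitted. Outside \eqref{E:r4}, all derivatives are expanded by the chain rule, and each derivative of $g$ is replaced by $\Phi$. Equation \eqref{E:r5} expresses conservation of charge.

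\begin{lemma}\label{L:equiv}
A solution of the RMHD$_\sigma$ system with $U\in C^2$ solves the reduced system. Conversely, let $U$ be a smooth solution of the reduced system on $[0,T]\times\T^3$ whose data satisfy both Gauss laws. In the self-gravitating case, assume also that $\Phi_j=\pa_jg$, the Einstein constraints and the wave coordinate condition hold at $t=0$. Then $U$ solves the RMHD$_\sigma$ system.
\end{lemma}

\begin{proof}
Only the converse needs proof. Let $\omega$ be a differential form with $\iota_u\omega=0$ and $\iota_ud\omega=0$ whose pullback to $\{t=0\}$ vanishes. Since $u$ is transverse to the slice, $\omega=0$ at $t=0$. Since $\mathcal L_u\omega=0$, it follows that $\omega\equiv0$.

By \eqref{E:r4}, this applies to the one-forms $dg_{\mu\nu}-\Phi_{\alpha\mu\nu}dx^\alpha$, so $\Phi=\pa g$. Next, \eqref{E:r1} gives $\nabla_\mu(nu^\mu)=0$, and then \eqref{E:r5} gives $\nabla_\mu\mathcal J^\mu=0$. Hence $dF$ and the dual of $\nabla_\nu F^{\mu\nu}-\mathcal J^\mu$ are closed three-forms. They are annihilated by $\iota_u$ because of \eqref{E:r3}, and their pullbacks vanish by the Gauss laws. This proves \eqref{E:maxwell}. Now \eqref{E:r1}--\eqref{E:r2} give \eqref{E:fluid}. Thus $\nabla_\mu T^{\mu\nu}=0$, and Einstein's equations follow in the self-gravitating case.
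\end{proof}

\section{The Geometry of the RMHD$_\sigma$ System}

In this section we fix $W\in\mathcal O$ and denote variations by dots. We write $\dot u^\mu=(\pa u^\mu/\pa u_j)\dot u_j$. This vector ranges over $u^\perp$.

\subsection{The characteristic covectors}\label{SS:char}

Regard \eqref{E:r1}--\eqref{E:r4} as equations for $W$, with $\kappa$ given. Their symbol at a covector $\xi$ is block diagonal. The kernel of the fluid block is given by
\begin{equation}\label{E:fluidsymbol}
\begin{gathered}
(u\cdot\xi)\dot\eta=0,\qquad \frac{(u\cdot\xi)\dot p}{(\rho+p)c_s^2}+\xi\cdot\dot u=0,\\
(\rho+p)(u\cdot\xi)\dot u^\nu+\Pi^{\mu\nu}\xi_\mu\dot p=0 .
\end{gathered}
\end{equation}
Suppose that $u\cdot\xi\ne0$. Then \eqref{E:fluidsymbol} has a non-zero solution only if $h^{-1}(\xi,\xi)=0$, where $h^{-1}=\Pi-c_s^{-2}u\otimes u$. The Maxwell block gives $\iota_u(\xi\wedge\dot F)=\iota_u(\xi\wedge*\dot F)=0$. Wedging with $\xi$ yields $\xi\wedge\dot F=\xi\wedge*\dot F=0$, and so $g^{-1}(\xi,\xi)\dot F=0$. In the same way \eqref{E:r4} gives $\dot g=0$ and $g^{-1}(\xi,\xi)\dot\Phi=0$. Every characteristic covector therefore satisfies
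\begin{equation}\label{E:char}
(u\cdot\xi)\;g^{-1}(\xi,\xi)\;h^{-1}(\xi,\xi)=0 .
\end{equation}

\subsection{The energy current}

Following \cite{Sp}, we add the currents of the fields to Christodoulou's current for the fluid:
\begin{equation}\label{E:current}
\begin{split}
\dot J^\mu={}&u^\mu\Big(\dot\eta^2+\frac{\dot p^2}{(\rho+p)c_s^2}+(\rho+p)g(\dot u,\dot u)\Big)+2\dot p\,\dot u^\mu\\
&-2T_{\rm em}^{\mu\nu}[\dot F]u_\nu+\sum\big(u^\mu\dot g^2+u^\mu\dot\Phi^\alpha\dot\Phi_\alpha-2\dot\Phi^\mu u^\alpha\dot\Phi_\alpha\big).
\end{split}
\end{equation}
The sum runs over the suppressed indices and is absent in the flat case. Write $\dot J^\mu=\langle\dW,\bA^\mu\dW\rangle$ with symmetric matrices $\bA^\mu(W)$. The matrix $\bA^0$ is positive definite. For the first line of \eqref{E:current} this follows from $c_s<1$ and $(\dot u^0)^2\le\Pi^{00}g(\dot u,\dot u)\le (u^0)^2g(\dot u,\dot u)$. For the second it is the positivity of the Maxwell and wave energy-momentum tensors on a pair of future timelike vectors.

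Multiply the principal parts of the eight equations in \eqref{E:r1}--\eqref{E:r4}, in order, by
\[
\dot\eta,\quad\dot p,\quad g_{\nu\lambda}\dot u^\lambda,\quad-\dot F_{\lambda\mu}u^\mu,\quad-{*\dot F}_{\lambda\mu}u^\mu,\quad-u^\alpha\dot\Phi_\alpha,\quad\dot\Phi^\beta,\quad\dot g .
\]
The sum is $\langle\dW,\bA^\mu\pa_\mu W\rangle$. As $\dW$ varies, these multipliers test every independent component of the equations. Write also $\nabla_\mu(\sigma e^\mu)=K^\mu(W)\pa_\mu W$ plus a function of $W$. The reduced system is then equivalent to
\begin{align}
\pa_tW+A^j(W)\pa_jW&=\mathfrak b(W)+\kappa\,G(W),\label{E:sysW}\\
\pa_t\kappa+v^j(W)\pa_j\kappa&=H^j(W)\pa_jW+\mathfrak b_1(W)+\kappa\,\mathfrak b_2(W).\label{E:sysk}
\end{align}
All coefficients are analytic on $\mathcal O$, and
\begin{equation}\label{E:AGH}
A^j=(\bA^0)^{-1}\bA^j,\qquad\langle\dW,\bA^0G\rangle=n\,g(\dot u,e),\qquad H^j=-\frac{K^j-K^0A^j}{nu^0}.
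\end{equation}
The current $\dot J^\mu+u^\mu\dk^2$ controls every principal term except $H^j\pa_jW$.

\subsection{The coupling of charge and vorticity}

For $k\in\R^3\setminus\{0\}$ put
\[
A(k)=k_jA^j-(v\cdot k)I,\qquad H(k)=k_jH^j .
\]
The matrix $A(k)$ is self-adjoint for the inner product $\bA^0$. Let $P_0(k)$ be the orthogonal projection onto its kernel. The next lemma is the exact form of \eqref{E:formal}.

\begin{lemma}\label{L:loop}
With $\xi=(-v\cdot k,k)$, we have
\[
H(k)P_0(k)G=-\frac{\sigma\,\xi_\mu F^{\mu\nu}e_\nu}{(\rho+p)(u^0)^2}.
\]
\end{lemma}

\begin{proof}
Since $u\cdot\xi=0$, the covector $\xi$ is spacelike. By \eqref{E:fluidsymbol}, the fluid part of $\ker A(k)=\ker\xi_\mu\bA^\mu$ is $\{\dot p=0,\ \xi\cdot\dot u=0\}$. Let $e_\perp$ be the $g$-orthogonal projection of $e$ onto the complement of $\xi$. Let $X$ be the variation whose only non-zero part is
\[
\dot u_X=\frac{n\,e_\perp}{(\rho+p)u^0}.
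\]
Then $X\in\ker A(k)$. For every $Y\in\ker A(k)$, \eqref{E:current} and \eqref{E:AGH} give
\[
\langle Y,\bA^0X\rangle=n\,g(\dot u_Y,e_\perp)=n\,g(\dot u_Y,e)=\langle Y,\bA^0G\rangle .
\]
Hence $X=P_0(k)G$. Since $k_jA^jX=(v\cdot k)X$, we obtain
\[
H(k)X=-\frac{\xi_\mu K^\mu X}{nu^0}=-\frac{\sigma\,\xi_\mu F^{\mu}{}_{\nu}\,\dot u_X^\nu}{nu^0}.
\]
By the antisymmetry of $F$, we may replace $e_\perp$ by $e$ in this expression.
\end{proof}

We also need a polynomial formula for $P_0$. Let
\[
m(z,k)=g^{-1}(\xi,\xi)\,h^{-1}(\xi,\xi),\qquad \xi=(-z-v\cdot k,k).
\]
This is a homogeneous polynomial of degree four in $(z,k)$. At $z=0$ the two factors are equal and positive, so $m(0,k)\gtrsim|k|^4$. By \eqref{E:char}, every non-zero eigenvalue $z$ of $A(k)$ satisfies $m(z,k)=0$. Since $A(k)$ is diagonalizable,
\begin{equation}\label{E:poly}
m(A(k),k)=m(0,k)P_0(k).
\end{equation}

\section{The Initial Data}\label{S:data}

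\subsection{Gevrey classes}

For a function $f$ on $\T^3$, for $r\in\{0,3\}$ and for $\ell>0$, put
\[
[f]_{n,r}=\sum_{j_1,\dots,j_n}\|\pa_{j_1}\cdots\pa_{j_n}f\|_{H^r},\qquad
\cN^r_m(f)=\sum_{n\ge0}(n+1)^m\frac{\ell^n}{n!^s}[f]_{n,r}.
\]
We write $\mathring\cN(f)$ for $\cN^3_0(f)$ with the term $n=0$ removed. The norm $\cN_0^3$ defines a Banach algebra $G^s_\ell$, and $G^s=\bigcup_{\ell>0}G^s_\ell$. We call smooth data $\mathring U=(\mathring W,\mathring\kappa)$ \emph{admissible} if $\mathring W$ takes values in $\mathcal O$ and the initial conditions of Lemma \ref{L:equiv} hold.

\subsection{A perturbation of a quiet fluid}\label{SS:bad}

Fix constants $\bar p$, $\bar\eta$ and $\bar B\ge0$, and let $\mathcal E=\rho(\bar p,\bar\eta)+\bar B^2/2$. All the data in this subsection have $\eta=\bar\eta$ and $g=\operatorname{diag}(-1,1,1,1)$. In the self-gravitating case we take $\pa_tg_{ij}=2(\mathcal E/3)^{1/2}\delta_{ij}$, and we determine the constants $\pa_tg_{0\mu}$ from the wave coordinate condition. The Einstein constraints then read
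\begin{equation}\label{E:constraints}
T^{00}=\mathcal E,\qquad T^{0j}=(\rho+p)u^0u^j+(E\times B)^j=0,
\end{equation}
where $E^j=F^{0j}$ and $B=(F_{23},F_{31},F_{12})$. We impose \eqref{E:constraints} in the flat case too.

The \emph{quiet data} are $p=\bar p$, $u_j=0$, $E=0$, $B=(0,0,\bar B)$ and $\kappa=0$. In the flat case they form a constant solution. In the self-gravitating case with $\bar B=0$ they launch a flat Friedmann universe.

At the quiet data, the Jacobian of $(T^{00},T^{0j})$ with respect to $(p,u_j)$ is diagonal, with entries $c_s^{-2}$ and $\rho+p$. So \eqref{E:constraints} determines $(p,u_j)$ as analytic functions of $(E,B)$ nearby. Any such pair of fields with $\operatorname{div}B=0$ thus gives admissible data, once we define $\kappa$ by Gauss' law:
\begin{equation}\label{E:gauss}
\kappa=\frac{\operatorname{div}E-\sigma E^ju_j}{nu^0}.
\end{equation}

Fix a non-zero function $\chi\ge0$ of class $G^2$, supported in the unit ball. Put
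\begin{equation}\label{E:scales}
r_j=2^{-j},\quad x_j=(10r_j,0,0),\quad\lambda_j=2^{j^2},\quad\epsilon_j=\exp\big(-4^{-j}\lambda_j^{1/2}\big),
\end{equation}
and
\[
\zeta(x)=\sum_{j\ge j_0}\frac{\epsilon_j}{\lambda_j}\,\chi\Big(\frac{x-x_j}{r_j}\Big)\sin(\lambda_jx^1).
\]
The ball of radius $3r_j$ about $x_j$ meets the support of only the $j^{th}$ term. For small $\delta>0$ and large $j_0$, let $\mathring U_{\delta,j_0}$ be the admissible data determined by
\begin{equation}\label{E:baddata}
E=(\zeta,\delta,0),\qquad B=(0,0,\bar B+\delta).
\end{equation}

\begin{lemma}\label{L:data}
The data $\mathring U_{\delta,j_0}$ belong to $G^s$ for every $s>2$. For fixed $s>2$ and $\ell>0$, they converge in $G^s_\ell$ to the quiet data as $\delta\to0$ and $j_0\to\infty$.
\end{lemma}

\begin{proof}
For $\theta>0$ and $X\ge1$ we have $\sum_nX^n/n!^\theta\le\exp(C_\theta X^{1/\theta})$. Hence the $j^{th}$ term of $\zeta$ and its first derivatives have $G^s_\ell$ norm at most
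\[
\epsilon_j\exp\big(Cr_j^{-1/(s-2)}+C\lambda_j^{1/s}\big).
\]
By \eqref{E:scales} this is summable in $j$. The data are analytic functions of $(\delta,\zeta,\pa_1\zeta)$. The first claim now follows from Lemma \ref{L:calculus}(d). The second follows by expanding in power series in the algebra $G^s_\ell$.
\end{proof}

\subsection{The homogeneous solution and its equations of variation}\label{SS:hom}

Fix $\delta>0$. Let $\bar U(t)$ be the solution of \eqref{E:sysW}--\eqref{E:sysk} that is independent of $x$ and has the data \eqref{E:baddata} with $\zeta=0$. It solves an ordinary differential equation, so it exists on some interval $[0,T_0]$.

The reduced system is invariant under the rotation $(x^1,x^2,x^3)\mapsto(x^1,-x^2,-x^3)$ and under $(F,\kappa)\mapsto(-F,-\kappa)$. The composition of these two maps acts on the values of $U$ by $(W,\kappa)\mapsto(RW,-\kappa)$, where $R$ is a constant matrix with $R^2=I$. By \eqref{E:constraints} and \eqref{E:gauss}, $\bar U(0)$ has $u^2=u^3=0$, $u^1<0$ and $\kappa=0$. It is therefore fixed by this symmetry, and so is $\bar U(t)$ for all $t$.

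In particular, the vectors $u^\mu$ and $F^{\mu\nu}e_\nu$ of this solution have no components in the directions $x^2$ and $x^3$. Lemma \ref{L:loop} then shows that, along $\bar U$,
\begin{equation}\label{E:Sigma}
H(k)P_0(k)G=\Sigma(t)\,k_1
\end{equation}
for a smooth real function $\Sigma$. At $t=0$ the only non-zero component of $e$ is $e^2=u^0(E^2-v^1B^3)$, where the superscripts are indices. Therefore
\[
\Sigma(0)=-\frac{\sigma\,(E^2-v^1B^3)(B^3-v^1E^2)}{(\rho+p)u^0}.
\]
This is not zero, because $E^2>0$, $B^3>0$ and $v^1<0$. We decrease $T_0$ so that
\begin{equation}\label{E:T0}
\Sigma\ne0\ \text{ on }[0,T_0],\qquad 4T_0\le1,\qquad 4T_0b\le1,\quad\text{where } b=\sup_{[0,T_0]}\Big|\frac{\pa_t\Sigma}{2\Sigma}\Big| .
\end{equation}

When working near $\bar U$, we replace $x^1$ by $x^1-\int_0^t\bar v^1$. This replaces $A^j$ by $A^j-\bar v^jI$, and we keep the name $A^j$. The equations of variation for $w=(\dW,\dk)$ are then
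\begin{equation}\label{E:EOV}
\begin{aligned}
\pa_t\dW+A^j\pa_j\dW&=\cC\dW+G\dk+f,\\
\pa_t\dk&=H^j\pa_j\dW+\cC_1\dW+\cC_2\dk+f_0,
\end{aligned}
\end{equation}
with coefficients that depend only on $t$. We abbreviate them as $Lw=\bff$, where $\bff=(f,f_0)$.

Let $R_\pm=(I\pm R)/2$. The symmetry implies that $R$ commutes with $\cC$ and $A^1$ and anticommutes with $A^2$ and $A^3$. It also gives $RG=-G$, $H^1R=-H^1$, and $H^jR=H^j$ for $j=2,3$. When $k_1=0$ we have $RA(k)R=-A(k)$, so $R$ commutes with the spectral projection $P_0(k)$. In summary,
\begin{equation}\label{E:parity}
\begin{gathered}
R\cC=\cC R,\qquad G=R_-G,\qquad H(k)R_-=k_1H^1,\\
R_+P_0(k)R_-=0\quad\text{if }k_1=0 .
\end{gathered}
\end{equation}

Fix $d_0>0$ such that the closed balls of radius $d_0$ about the states $\bar W(t)$ lie in $\mathcal O$. If $\bar U+w$ is a $C^2$ solution of the reduced system and $|w|\le d_0$, then Taylor's formula gives
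\begin{equation}\label{E:quadratic}
|Lw|\lesssim|w|\big(|w|+|\pa_xw|\big),\qquad|\pa_xLw|\lesssim|w|\big(|\pa_xw|+|\pa_x^2w|\big)+|\pa_xw|^2 .
\end{equation}

\section{The Well-Posedness and Non-Existence Theorems}\label{S:theorems}

Both theorems hold in the flat case and in the self-gravitating case.

\begin{theorem}[Well-posedness for $s\le2$]\label{T:exist}
Let $1\le s\le2$, and let $\mathring U\in G^s_{\ell_0}$ be admissible data on $\T^3$. Then there are $T>0$ and $\ell_1>0$ such that the RMHD$_\sigma$ system has a smooth solution $U\in C([0,T],G^s_{\ell_1})$ with these data. It is the only solution in $\bigcup_{\ell>0}C([0,T],G^s_\ell)$. The same $T$ and $\ell_1$ serve for all admissible data in a $G^s_{\ell_0}$ neighborhood of $\mathring U$. On this set of data the solution map is Lipschitz into $C([0,T],G^s_{\ell_1})$.
\end{theorem}

\begin{theorem}[Non-existence for $s>2$]\label{T:nonexist}
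Let $\delta>0$ be small and $j_0$ be large. Then there are no $T,r>0$ for which the RMHD$_\sigma$ system has a solution $U\in C^2([0,T]\times\{|x|\le r\})$ with the data $\mathring U_{\delta,j_0}$.
\end{theorem}

\begin{corollary}
Let $s>2$ and $\ell>0$. Every $G^s_\ell$ neighborhood of the quiet data contains admissible data that have no smooth development, and no solution $U\in C([0,T],H^N)$ for any $N\ge4$ and $T>0$.
\end{corollary}

\begin{proof}
A smooth development can be written in wave coordinates near the origin. A solution in $C([0,T],H^4)$ is $C^2$, by Sobolev embedding and the equations. Now apply Lemma \ref{L:data} and Theorem \ref{T:nonexist}.
\end{proof}

\begin{remark}
Theorem \ref{T:nonexist} involves the data only near the origin. In the flat case we may therefore apply a $G^2$ cutoff to $E$ and to a vector potential of $B-(0,0,\bar B)$. This gives compactly supported counterexamples on $\R^3$, measured from the quiet state. We make no claim about solutions rougher than $C^2$.
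\end{remark}

\subsection{An outline of the proofs}

To prove Theorem \ref{T:exist}, we give the $n^{th}$ derivatives of $\kappa$ an extra weight $1/(n+1)$. For $s\le2$ each of the two coupling terms, $\kappa G$ and $H^j\pa_jW$, then costs one factor of $n$. A shrinking Gevrey radius pays for that factor.

To prove Theorem \ref{T:nonexist}, we extract the operator $\pa_t^2-\Sigma\pa_1$ from \eqref{E:EOV}. This operator controls no derivatives in $x^2$ or $x^3$. The relations \eqref{E:parity} ensure that the dangerous error terms contain none either. The resulting Carleman estimate is used twice. First it shows that a hypothetical solution equals $\bar U$ between the packets, so that each packet evolves by itself. Then it shows that each packet stays so small that its evolution is essentially linear. The growing mode then gives a contradiction.

\subsection{Proof of Theorem \ref{T:exist}}

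By Lemma \ref{L:equiv}, it suffices to solve \eqref{E:sysW}--\eqref{E:sysk}. Choose $d>0$ such that the closed $d$-neighborhood $\mathcal K$ of the range of $\mathring W$ lies in $\mathcal O$. Let $c_*$ be the constant of Lemma \ref{L:calculus}(d) for $\mathcal K$ and for the coefficients of the system and their first derivatives.

Let $\ell\le\min(1,\ell_0)$ be small, let $\beta$ be large, and put $T=1/\beta$. At time $t$ we evaluate all Gevrey norms with the radius $\ell e^{-\beta t}$. Define
\[
\tn{U}_r=\sup_{[0,T]}\big(\cN_0^r(W)+\cN^r_{-1}(\kappa)\big)+\beta\int_0^T\big(\cN_1^r(W)+\cN_0^r(\kappa)\big)\,dt .
\]
Let $\mathcal B$ be the set of smooth $U$ such that, on $[0,T]\times\T^3$,
\begin{equation}\label{E:ball}
\tn{U}_3\le M,\qquad\mathring\cN(W)\le c_*,\qquad|\pa_tW|\le M_1,\qquad|W-\mathring W|\le d .
\end{equation}
We will choose $\ell$, $M$, $M_1$ and $\beta$ in this order. Constants $C$ may depend on the first three.

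\subsubsection{The linear estimate}
Let $\widetilde U\in\mathcal B$, and consider
\begin{equation}\label{E:linear}
\big(\pa_t+A^j(\widetilde W)\pa_j\big)W=f,\qquad\big(\pa_t+v^j(\widetilde W)\pa_j\big)\kappa=f_0 .
\end{equation}
These linear symmetric hyperbolic equations have smooth solutions for smooth data and sources. The current \eqref{E:current} gives the usual estimate (see \cite{Ma,Sp})
\[
\|W(t)\|_{H^r}\le C_{\mathcal K}\,e^{Ct}\Big(\|W(0)\|_{H^r}+\int_0^t\|f\|_{H^r}\Big),\qquad r\in\{0,3\},
\]
and the same estimate holds for $\kappa$. For large $\beta$ we have $e^{CT}\le2$.

We apply this to each $n^{th}$ spatial derivative of \eqref{E:linear}. If $0\le a(t)\le a_0+\int_0^th$ with $h\ge0$, then Fubini's theorem and $\beta T=1$ give
\[
\sup_{[0,T]}e^{-\beta nt}a+\beta(n+1)\int_0^Te^{-\beta nt}a\,dt\le3\Big(a_0+\int_0^Te^{-\beta nt}h\,dt\Big).
\]
Multiply by $\ell^n/n!^s$ for $W$, and by $\ell^n/((n+1)n!^s)$ for $\kappa$, and sum. Lemma \ref{L:calculus}(c,d) bounds the commutators, and we obtain
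\begin{equation}\label{E:linest}
\tn{U}_r\le C_0\Big(\cN^r_0(U(0))+\int_0^T\big(\cN_0^r(f)+\cN^r_{-1}(f_0)\big)dt\Big)+\frac C\beta\tn{U}_r .
\end{equation}
Here $C_0\ge3$ depends only on $\mathcal K$. The inequality also holds when the sums defining $\tn{U}_r$ are truncated at any finite order. The last term can therefore be absorbed for large $\beta$.

\subsubsection{The iteration}
Choose $\ell$ so small that $C_0\mathring\cN(\mathring W)\le c_*/2$, and let $M=2C_0\cN_0^3(\mathring U)+1$. Given $\widetilde U\in\mathcal B$, let $U$ solve \eqref{E:linear} with data $\mathring U$, where $f$ and $f_0$ are the right-hand sides of \eqref{E:sysW}--\eqref{E:sysk} evaluated at $\widetilde U$. By Lemma \ref{L:calculus}(a,b,d),
\[
\int_0^T\big(\cN_0^3(f)+\cN_{-1}^3(f_0)\big)dt\le C\int_0^T\big(1+\cN_1^3(\widetilde W)+\cN_0^3(\widetilde\kappa)\big)dt\le\frac C\beta .
\]
Hence $\tn{U}_3\le M$ for large $\beta$. Summing only over $n\ge1$ gives $\mathring\cN(W)\le c_*/2+C/\beta$. The equation bounds $|\pa_tW|$ by a constant that depends only on $\mathcal K$ and $M$, and we take this constant as $M_1$. Then $|W-\mathring W|\le M_1/\beta$. So $\widetilde U\mapsto U$ maps $\mathcal B$ to itself for large $\beta$. The time-independent function $\mathring U$ belongs to $\mathcal B$ and starts the iteration.

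Now take two elements of $\mathcal B$, with difference $(\dW,\dk)$. The difference of their images solves a system \eqref{E:linear} with zero data. By the mean value theorem and Lemma \ref{L:calculus}(a,b,d), its sources satisfy
\[
\cN_0^0(f)+\cN^0_{-1}(f_0)\le C\big(\cN_1^0(\dW)+\cN^0_0(\dk)\big)+C\,\Gamma(t)\,\cN_0^0(\dW).
\]
Here $\Gamma$ is the sum of the norms $\cN_0^3(\kappa)$ of the two elements and their images, so that $\int_0^T\Gamma\le4M/\beta$. By \eqref{E:linest}, the map has Lipschitz constant $C/\beta$ for $\tn{\cdot}_0$, and the iterates converge.

The norm $\tn{\cdot}_0$ controls the norm of $C([0,T],G^s_{\ell/3})$, because the factor $(e/3)^n$ absorbs any power of $n$. The limit is therefore a solution in that space, and it is smooth in $t$ by the equations.

The construction is uniform for data near $\mathring U$. The same difference estimate, with the data term of \eqref{E:linest} retained, gives the Lipschitz dependence. Finally, any two Gevrey solutions with the same data satisfy \eqref{E:ball} if we decrease $\ell$ and increase $M$, $M_1$ and $\beta$. They therefore agree for a short time, and hence on $[0,T]$ by continuation. \qed

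\subsection{The Carleman estimate}

For the rest of this section we work on $[0,T_0]\times\R^3$, in the setting of Section \ref{SS:hom}. We use weights $e^{-\tau\varphi}$ with $\tau\ge1$ and
\[
\varphi(t,x)=\psi(t)+\vartheta(x),\qquad\psi(t)=t-\frac{t^2}{4T_0}.
\]
Thus $1/2\le\psi'\le1$ and $t/2\le\psi\le t$. The function $\vartheta\ge0$ is bounded and Lipschitz, with $|\pa_x\vartheta|\le c_0$. We fix $c_0\in(0,1/2]$ so small that $\pa_\mu\varphi\,\dot J^\mu\gtrsim|\dW|^2$ along $\bar U$ for all such $\vartheta$. Put
\[
\|w\|=\|e^{-\tau\varphi}w\|_{L^2([0,T_0]\times\R^3)},\qquad\|w\|_1=\tau\|w\|+\|\pa_xw\| .
\]

\begin{proposition}\label{P:carleman}
For all large $\tau$ and all $w\in C^2_c([0,T_0)\times\R^3)$,
\begin{equation}\label{E:carleman}
\tau^{3/2}\|w\|\lesssim\|Lw\|_1+\tau^2\|w(0)\|_{H^2}.
\end{equation}
\end{proposition}

The proof uses Lemmas \ref{L:weighted} and \ref{L:heat}, which are proved in the next subsection.

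\begin{proof}
\emph{Step 1: symbols.} Let $\cS^m$ be the class of matrix functions $a(t,k;\tau)$ that are holomorphic in the tube $|\operatorname{Im}k|<2\tau$ and satisfy $|\pa_t^la|\le C_l(|k|+\tau)^m$ there for all $l$. They act as Fourier multipliers in $x$, so composition is exact multiplication. We write $\cS^m(X,Y,\dots)$ for a sum of such multipliers applied to $X,Y,\dots$. Their mapping properties are given in Lemma \ref{L:mult}.

In the tube, $|m(0,k)-m(0,\operatorname{Re}k)|\lesssim\tau(|\operatorname{Re}k|+\tau)^3$. For a large constant $C_*$, the polynomial $D=m(0,k)+C_*\tau^4$ therefore satisfies $|D|\gtrsim(|k|+\tau)^4$ there. Write $m(0,k)-m(z,k)=z\,m_1(z,k)$. With $A=A(k)$ and $H=H(k)$, define
\[
P=\frac{m(A,k)}{D}\in\cS^0,\qquad N=\frac{m_1(A,k)}D\in\cS^{-1},\qquad Z=\frac{C_*\tau^4}D\in\tau\cS^{-1}.
\]
By \eqref{E:poly} and \eqref{E:Sigma},
\begin{equation}\label{E:algebra}
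PA=0,\qquad I=P+NA+Z,\qquad HPG=(1-Z)\Sigma k_1 .
\end{equation}
Let $\mathcal M=P'+P\cC\in\cS^0$. By \eqref{E:poly} and \eqref{E:parity}, the polynomial $R_+m(A,k)R_-$ vanishes for $k_1=0$, so it is divisible by $k_1$. Using \eqref{E:parity} again, we find
\begin{equation}\label{E:gain}
R_+\mathcal MR_-,\ \ R_+PG\in k_1\cS^{-1},\qquad(H'+H\mathcal M)R_-\in k_1\cS^0 .
\end{equation}
For the last statement, split $H=HR_++k_1H^1$.

\emph{Step 2: new unknowns.} Let $w=(\dW,\dk)$ and $Lw=\bff$. Define
\begin{equation}\label{E:QVy}
Q=\dk+HN\dW,\qquad V=(P-i\mathcal MN)\dW,\qquad V_+=R_+V,\qquad y=iHV .
\end{equation}
We differentiate, using $\dW'=-iA\dW+\cC\dW+G\dk+f$ and \eqref{E:algebra}:
\begin{align*}
Q'&=iH(I-NA)\dW+\cS^0(\dW,\dk,\bff),\\
V'&=\mathcal M(I-NA)\dW+PG\dk+\cS^{-1}(\dW,\dk)+\cS^0(\bff).
\end{align*}
Now $(I-NA)\dW=(P+Z)\dW=V+\cS^{-1}(\tau\dW)$. Hence
\begin{align*}
Q'&=y+\cS^0(\tau\dW,\dk,\bff),\\
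V'&=\mathcal MV+PG\dk+\cS^{-1}(\tau\dW,\dk)+\cS^0(\bff).
\end{align*}
In the term $\mathcal MV$ write $V=V_++R_-V$, and note that $V=\cS^0(\dW)$. Then \eqref{E:gain} gives
\begin{equation}\label{E:Vplus}
V_+'=\cS^0(V_+)+k_1\cS^{-1}(\dW,\dk)+\cS^{-1}(\tau\dW,\dk)+\cS^0(\bff).
\end{equation}
Next,
\[
y'=i(H'+H\mathcal M)V+i(1-Z)\Sigma k_1\dk+\cS^0(\tau\dW,\dk)+\cS^1(\bff).
\]
We use \eqref{E:gain}, the fact that $Zk_1\in\tau\cS^0$, and $\dk=Q+\cS^0(\dW)$. The result is
\begin{equation}\label{E:heat}
Q'=y+f_1,\qquad y'=\Sigma\,\pa_1Q+f_2,
\end{equation}
where
\begin{equation}\label{E:f12}
f_1=\cS^0(\tau\dW,\dk,\bff),\qquad f_2=\cS^1(V_+,\bff)+k_1\cS^0(\dW)+\tau\cS^0(\dW,\dk).
\end{equation}
These identities hold for every $\tau\ge1$.

\emph{Step 3: estimates.} Let $\cF$ be the right-hand side of \eqref{E:carleman}, and let
\[
X=\tau\|\dk\|+\tau^{-1}\|\pa_1\dk\| .
\]
Apply Lemma \ref{L:weighted} to $\dW$ and to $\pa_1\dW$, and absorb the term $\cC\dW$. For large $\tau$ this gives
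\begin{equation}\label{E:Wbound}
\tau^2\|\dW\|+\|\pa_1\dW\|\lesssim X+\cF .
\end{equation}
The same lemma, applied to \eqref{E:Vplus} and its spatial derivatives, gives
\[
\tau\|V_+\|_1\lesssim\|V_+\|_1+\|\pa_1\dW\|+\|\pa_1\dk\|+\tau\|\dW\|+\|\dk\|+\cF .
\]
Hence $\|V_+\|_1\lesssim X+\cF$. It now follows from \eqref{E:f12} that
\[
\|f_2\|+\tau\|f_1\|+\tau^{-1}\|\pa_1f_1\|\lesssim X+\cF .
\]
Also $\tau\|(Q,y)(0)\|_{L^2}+\|\pa_1(Q,y)(0)\|_{L^2}\lesssim\tau^2\|w(0)\|_{H^2}$. Lemma \ref{L:heat} therefore yields
\[
\tau\|Q\|+\tau^{-1}\|\pa_1Q\|\lesssim\tau^{-1/2}(X+\cF).
\]
Since $\dk=Q+\cS^0(\dW)$, this and \eqref{E:Wbound} give $X\lesssim\tau^{-1/2}(X+\cF)$. For large $\tau$ we conclude that $\tau^{1/2}X\lesssim\cF$. Together with \eqref{E:Wbound}, this proves \eqref{E:carleman}.
\end{proof}

Although \eqref{E:carleman} loses a derivative, it applies to the nonlinear system.

\begin{corollary}\label{C:nonlinear}
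Let $w\in C^2_c([0,T_0)\times\{|x|<1\})$ satisfy $|w|\le d_0$ and $|\pa_xw|+|\pa_x^2w|\le M_0$. Suppose that $\bar U+w$ solves the reduced system in $\{\varphi<d\}$. Then, for $\tau\ge\tau_0(M_0)$,
\[
\|w\|\lesssim e^{-\tau d}\|w\|_{C^2}+\tau^{1/2}\|w(0)\|_{H^2},
\]
with a constant that depends on $w$ only through $M_0$.
\end{corollary}

\begin{proof}
Integration by parts in $x$ gives
\[
\int e^{-2\tau\varphi}|\pa_xw|^4\lesssim\int e^{-2\tau\varphi}|w|\,|\pa_xw|^2\big(|\pa_x^2w|+\tau|\pa_xw|\big).
\]
By the Cauchy--Schwarz inequality, $\big\||\pa_xw|^2\big\|\lesssim\tau\|w\|$. In $\{\varphi<d\}$ we use \eqref{E:quadratic}. Elsewhere we use $|Lw|+|\pa_xLw|\lesssim\|w\|_{C^2}$. Thus
\[
\|Lw\|_1\lesssim\tau\|w\|+\tau e^{-\tau d}\|w\|_{C^2}.
\]
The first term is absorbed by the left-hand side of \eqref{E:carleman}.
\end{proof}

\subsection{Proofs of Lemma \ref{L:weighted} and Lemma \ref{L:heat}}

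In both lemmas the unknowns belong to $C^1([0,T_0],L^2)\cap C([0,T_0],H^1)$ and vanish at $t=T_0$.

\begin{lemma}\label{L:weighted}
For large $\tau$,
\[
\tau\|\dW\|\lesssim\|(\pa_t+A^j\pa_j)\dW\|+\tau^{1/2}\|\dW(0)\|_{L^2}.
\]
The same estimate holds with $\pa_t$ in place of $\pa_t+A^j\pa_j$. In that case the unknown need only belong to $C^1([0,T_0],L^2)$.
\end{lemma}

\begin{proof}
The matrices $\bA^\mu$ depend only on $t$, so
\[
|\pa_\mu\dot J^\mu|\lesssim|\dW|^2+|\dW|\,|(\pa_t+A^j\pa_j)\dW| .
\]
Integrate $\pa_\mu(e^{-2\tau\varphi}\dot J^\mu)$ over $[0,T_0]\times\R^3$. By the choice of $c_0$,
\[
\tau\|\dW\|^2\lesssim\|\dW\|^2+\|\dW\|\,\|(\pa_t+A^j\pa_j)\dW\|+\|\dW(0)\|_{L^2}^2 .
\]
This proves the first claim. For the second, use the current $(|\dW|^2,0,0,0)$.
\end{proof}

\begin{lemma}\label{L:heat}
Let $(Q,y)$ solve \eqref{E:heat}. For large $\tau$,
\begin{align*}
\tau^{3/2}\|Q\|+\tau^{-1/2}\|\pa_1Q\|\lesssim{}&\|f_2\|+\tau\|f_1\|+\tau^{-1}\|\pa_1f_1\|\\
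&+\tau\|(Q,y)(0)\|_{L^2}+\|\pa_1(Q,y)(0)\|_{L^2}.
\end{align*}
\end{lemma}

\begin{proof}
Multiplying $(Q,y)$ by $e^{-\tau\vartheta}$ adds a term of size $O(\tau|Q|)$ to $f_2$, and it changes $\pa_1$ by $O(\tau)$. All resulting errors are absorbed or are already present in the estimate. We may thus assume that $\vartheta=0$ and take the Fourier transform in $x$.

Fix $k$ with $k_1\ne0$. Let $a(t)$ be either continuous square root of $i\Sigma(t)k_1$, and let $\alpha=\operatorname{Re}a$. Then $\alpha^2=|\Sigma k_1|/2$ and $|\alpha'|\le b|\alpha|$. For a scalar function $Y$ with $Y(T_0)=0$, put $h=e^{-\tau\psi}Y$ and $\mu=\tau\psi'-\alpha$. Then
\[
e^{-\tau\psi}(Y'-aY)=\big(h'-i(\operatorname{Im}a)h\big)+\mu h .
\]
Squaring and integrating the cross term by parts gives
\[
\int_0^{T_0}e^{-2\tau\psi}|Y'-aY|^2\ge\int_0^{T_0}(\mu^2-\mu')|h|^2-\mu(0)|Y(0)|^2 .
\]
By \eqref{E:T0}, $-\mu'\ge\tau/(2T_0)-b\tau-b|\mu|\ge\tau-b|\mu|$. For large $\tau$ we therefore have $\mu^2-\mu'\ge(\mu^2+\tau)/2$. Moreover $\alpha^2\le2\tau(\mu^2+\tau)$. Consequently
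\begin{equation}\label{E:scalar}
\Big(\tau+\frac{|k_1|}\tau\Big)\int e^{-2\tau\psi}|Y|^2\lesssim\int e^{-2\tau\psi}|Y'-aY|^2+\big(\tau+|k_1|^{1/2}\big)|Y(0)|^2 .
\end{equation}

The functions $y\pm aQ$ satisfy
\[
(y\pm aQ)'=\pm a(y\pm aQ)+f_2\pm af_1\pm a'Q .
\]
Apply \eqref{E:scalar} to both, and absorb the last terms using $|a'Q|\le b|aQ|$. Now integrate in $k$ and use $|k_1|^{1/2}\le\tau+|k_1|/\tau$. This bounds $\tau^{1/2}\|y\|+\tau^{-1/2}\|\pa_1Q\|$ by the right-hand side of the asserted estimate. Finally, Lemma \ref{L:weighted} gives
\[
\tau^{3/2}\|Q\|\lesssim\tau^{1/2}\big(\|y\|+\|f_1\|\big)+\tau\|Q(0)\|_{L^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T:nonexist}}

Suppose that a $C^2$ solution $U$ exists near the origin for $t\ge0$. By Lemma \ref{L:equiv} it solves the reduced system. Put $w=U-\bar U$. Since $w(0,0)=0$, we may shrink the neighborhood so that $|w|\le d_0$ and $w$ is bounded in $C^2$. Constants may now depend on this bound. We always take $j$ large.

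\subsubsection{The packets evolve separately}
Let $|x_*-x_j|=2r_j$. Then $w(0,\cdot)=0$ on the ball of radius $r_j$ about $x_*$. Take
\[
\vartheta(x)=c_0\min(|x-x_*|,r_j),\qquad 0<d<c_0r_j .
\]
The set $\{\varphi\le d\}$ is a compact subset of $[0,2c_0r_j)\times\{|x-x_*|<r_j\}$. Let $\chi_*$ be a smooth cutoff, with values in $[0,1]$, that is supported in the latter set and equals $1$ on $\{\varphi\le d\}$. Corollary \ref{C:nonlinear} gives $\|\chi_*w\|\le C_{j,d}\,e^{-\tau d}$ for all large $\tau$. Letting $\tau\to\infty$ shows that $w=0$ in $\{\varphi<d\}$.

Put $T_j=c_0r_j/4$. Letting $d$ and $x_*$ vary, we find that
\[
w=0\qquad\text{for}\quad0\le t\le T_j,\quad\tfrac32r_j\le|x-x_j|\le\tfrac52r_j .
\]
Define $w_j=w$ for $|x-x_j|\le2r_j$, and $w_j=0$ elsewhere. Then $\bar U+w_j$ is a solution on $[0,T_j]\times\R^3$. The functions $w_j$ have compact support and are bounded in $C^2$ uniformly in $j$.

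\subsubsection{Each packet stays small}
Write $\lambda=\lambda_j$ and $\epsilon=\epsilon_j$. By Section \ref{SS:bad}, $\|w_j(0)\|_{H^2}\lesssim\lambda^2\epsilon$. Multiply $w_j$ by a cutoff in time that equals $1$ on $[0,T_j/2]$ and is supported in $[0,T_j)$. The $C^2$ norm of the product is $O(T_j^{-2})=O(\lambda)$, and its spatial derivatives remain uniformly bounded. Apply Corollary \ref{C:nonlinear} with
\[
\vartheta=0,\qquad d=\frac{T_j}4,\qquad\tau=\frac{4\log(1/\epsilon)}{T_j}.
\]
By \eqref{E:scales}, $\tau\to\infty$ as $j\to\infty$, and $\tau\lesssim\lambda^{1/2}$. Also $e^{-\tau d}=\epsilon$. On the interval $[0,t_j]$, where $t_j=T_j/40$, the weight is at least $\epsilon^{1/10}$. Therefore
\[
\|w_j\|_{L^2([0,t_j]\times\R^3)}\lesssim\lambda^3\epsilon^{9/10}.
\]
Since $\pa_tw_j$ is bounded, it follows that $\sup_{[0,t_j]}\|w_j(t)\|_{L^2}^2\lesssim\lambda^3\epsilon^{9/10}$ as well.

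Let $\bff=Lw_j$. By \eqref{E:quadratic} and interpolation with the $H^2$ bound,
\[
\|\bff(t)\|_{L^1}\lesssim\|w_j(t)\|_{L^2}\|w_j(t)\|_{H^1}\lesssim\|w_j(t)\|_{L^2}^{3/2}.
\]
Combining these estimates gives
\begin{equation}\label{E:forcing}
\int_0^{t_j}\|\bff(t)\|_{L^1}^2\,dt\lesssim\big(\lambda^3\epsilon^{9/10}\big)^{5/2}\le\lambda^8\epsilon^{9/4}.
\end{equation}

\subsubsection{The growing mode}
From now on $(\dW,\dk)$ and $\bff$ denote the Fourier transforms of $w_j$ and $Lw_j$ at the single frequency $k=(\lambda,0,0)$. Define $Q$ and $y$ by \eqref{E:QVy} with $\tau=1$. Then \eqref{E:heat} and \eqref{E:f12} give
\[
Q'=y+O\big(|\dW|+|Q|+|\bff|\big),\qquad y'=i\Sigma\lambda Q+O\big(\lambda|\dW|+|Q|+\lambda|\bff|\big).
\]
Let $a$ be the square root of $i\Sigma\lambda$ with positive real part. Thus $\operatorname{Re}a\ge\gamma\sqrt\lambda$ for a constant $\gamma>0$. Put
\[
Y_\pm=Q\pm\frac ya,\qquad|Y|^2=|Y_+|^2+|Y_-|^2,\qquad\Xi^2=\lambda\langle\dW,\bA^0\dW\rangle,
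\]
where the inner product is Hermitian. The equations above give the first of the following inequalities. The second follows from \eqref{E:EOV}, because $\bA^0A(k)$ is real and symmetric:
\begin{align*}
|Y_\pm'\mp aY_\pm|&\lesssim|Y|+\Xi+\sqrt\lambda\,|\bff|,\\
|(\Xi^2)'|&\lesssim\Xi^2+\sqrt\lambda\,\Xi\,|Y|+\lambda|\bff|^2 .
\end{align*}
For $0<\nu<1$ let $\mathcal I=2|Y_+|^2-|Y_-|^2-\nu\Xi^2$. Then
\begin{align*}
\mathcal I'-\gamma\sqrt\lambda\,\mathcal I\ge{}&\gamma\sqrt\lambda\big(2|Y_+|^2+3|Y_-|^2+\nu\Xi^2\big)-C\nu\sqrt\lambda\,\Xi\,|Y|\\
&-C\big(|Y|^2+\Xi^2+\lambda|\bff|^2\big).
\end{align*}
We have $2\nu\,\Xi|Y|\le\sqrt\nu\,(\nu\Xi^2+|Y|^2)$. Fix $\nu$ small, and then take $\lambda$ large. The right-hand side is then at least $-C\lambda|\bff|^2$. Since $w_j$ is bounded, $\mathcal I(t_j)\lesssim\lambda$. Integrating and using \eqref{E:forcing}, we obtain
\begin{equation}\label{E:upper}
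\mathcal I(0)\lesssim\lambda e^{-\gamma\sqrt\lambda\,t_j}+\lambda^9\epsilon^{9/4}\lesssim\lambda^9\epsilon^{9/4}.
\end{equation}
In the last step we used that $t_j$ is a fixed multiple of $2^{-j}$, so that $\gamma\sqrt\lambda\,t_j\ge3\log(1/\epsilon)$ for large $j$.

It remains to compute $\mathcal I(0)$ from the data. The initial value of $W$ is an analytic function of $\zeta$, so $|\dW(0)|\lesssim\epsilon r_j^3/\lambda$. By \eqref{E:gauss}, the $\kappa$ component of $w_j(0,x)$ is
\[
\frac{\epsilon}{\bar n\bar u^0}\,\chi\Big(\frac{x-x_j}{r_j}\Big)\cos(\lambda x^1)+O\Big(\frac\epsilon{\lambda r_j}\Big),
\]
and it is supported in the ball of radius $r_j$ about $x_j$. Since $\lambda r_j\to\infty$, we get $\dk(0)=(c+o(1))\epsilon r_j^3$ for a constant $c>0$. Hence
\[
Q(0)=(c+o(1))\epsilon r_j^3,\qquad|y(0)|\lesssim\epsilon r_j^3,\qquad\Xi(0)\lesssim\lambda^{-1/2}\epsilon r_j^3 .
\]
It follows that $\mathcal I(0)=(c^2+o(1))\epsilon^2r_j^6$. Now \eqref{E:upper} gives
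\[
r_j^6\lesssim\lambda_j^9\,\epsilon_j^{1/4}.
\]
By \eqref{E:scales}, this is false for large $j$. The contradiction proves Theorem \ref{T:nonexist}. \qed

\appendix
\section{Gevrey Calculus and Weighted Multipliers}

The two lemmas below are standard in nature. We include their short proofs.

\begin{lemma}\label{L:calculus}
Let $s\ge1$ and $r\in\{0,3\}$. The following hold, with constants independent of $\ell$.
\begin{enumerate}
\item[(a)] $\cN_0^r(fh)\lesssim\cN_0^3(f)\,\cN_0^r(h)$, and $\cN_0^0(f\pa_xh)\lesssim\cN_0^0(f)\,\cN_0^3(h)$.
\item[(b)] If $s\le2$, then $\cN^r_{-1}(f\pa_xh)\lesssim\ell^{-1}\cN_0^3(f)\,\cN_1^r(h)$.
\item[(c)] Let $m\in\{-1,0\}$, and let $\pa_I$ run over the ordered spatial derivatives of order $n$. Then
\[
\sum_{n\ge1}(n+1)^m\frac{\ell^n}{n!^s}\sum_I\big\|[\pa_I,f]\pa_xh\big\|_{H^r}\lesssim\ell^{-1}\cN_0^3(f)\,\cN^r_{m+1}(h).
\]
This remains true if the sum on the left and the sum defining $\cN^r_{m+1}(h)$ are truncated at the same order.
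\item[(d)] Let $\Psi$ be analytic near a compact set $\mathcal K$. There is a $c_*>0$ such that $\cN_0^3(\Psi(W))\lesssim(1+\|W\|_{H^3})^3$ whenever $W$ takes values in $\mathcal K$ and $\mathring\cN(W)\le c_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Leibniz' rule together with
\[
\|fh\|_{H^r}\lesssim\|f\|_{H^3}\|h\|_{H^r},\qquad\|f\pa_xh\|_{L^2}\lesssim\|f\|_{L^2}\|h\|_{H^3}.
\]
With $\omega_n=\ell^n/n!^s$ we have $\binom ni\omega_n\le\omega_i\omega_{n-i}$. This gives (a). For (b) and (c), note that
\[
\binom ni\omega_n=\ell^{-1}\binom ni^{1-s}(n-i+1)^s\,\omega_i\,\omega_{n-i+1}.
\]
If $s\le2$, then $(n-i+1)^s\le(n+1)(n-i+1)$, which gives (b). In (c) only the terms with $i\ge1$ occur. For these $\binom ni\ge n-i+1$, so the factor in front of $\omega_i\omega_{n-i+1}$ is at most $\ell^{-1}(n-i+1)$. Also $n-i+1\le n$, which justifies the truncation.

For (d), analyticity gives $\|\Psi^{(l)}(W)\|_{H^3}\le C^{l+1}l!\,(1+\|W\|_{H^3})^3$. By Fa\`a di Bruno's formula, for $n\ge1$,
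\[
\frac{[\Psi(W)]_{n,3}}{n!}\le(1+\|W\|_{H^3})^3\sum_{l=1}^nC^{l+1}\sum_{\substack{n_1+\dots+n_l=n\\ n_i\ge1}}\ \prod_{i=1}^l\frac{[W]_{n_i,3}}{n_i!}.
\]
Multiply by $\ell^n/n!^{s-1}$, use $n_1!\cdots n_l!\le n!$, and sum over $n$. The result is bounded by a geometric series in $C\mathring\cN(W)$.
\end{proof}

\begin{lemma}\label{L:mult}
If $a\in\cS^0$, then $\|aw\|\lesssim\|w\|$ and $\|aw\|_1\lesssim\|w\|_1$. If $a\in\cS^{-1}$, then $\|aw\|_1\lesssim\|w\|$. If $a\in\cS^1$, then $\|aw\|\lesssim\|w\|_1$.
\end{lemma}

\begin{proof}
Fix $t$ and $a\in\cS^0$. Let $\theta$ be a unit vector. Shifting the contour in the Fourier inversion formula shows that $e^{\tau\theta\cdot x}\,a\,e^{-\tau\theta\cdot x}$ is the multiplier $a(t,k+i\tau\theta)$. It is therefore bounded on $L^2$.

Tile $\R^3$ by cubes of side $1/\tau$, and let $\mathbf 1_z$ be the indicator function of the cube with center $z$. Choosing $\theta$ in the direction of $z_1-z_2$ gives
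\[
\|\mathbf 1_{z_1}a\,\mathbf 1_{z_2}\|_{L^2\to L^2}\lesssim e^{-\tau|z_1-z_2|}.
\]
Since $|\pa_x\vartheta|\le1/2$, conjugation by $e^{-\tau\vartheta}$ leaves the bound $Ce^{-\tau|z_1-z_2|/2}$. Schur's test now gives $\|aw\|\lesssim\|w\|$. The second bound follows because $a$ commutes with $\pa_x$.

If $a\in\cS^{-1}$, then $\tau a$ and $k_ja$ belong to $\cS^0$. If $a\in\cS^1$, divide and multiply it by $9\tau^2+k_jk_j$, whose modulus in the tube is comparable to $(|k|+\tau)^2$. This gives $a=\tau a_0+k_ja_j$ with $a_0,a_j\in\cS^0$.
\end{proof}

\end{document}
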